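\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{introtheorem}{Theorem}
\newtheorem{introcor}[introtheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{convention}[theorem]{Convention}

\newcommand{\rk}{\operatorname{rk}}
\newcommand{\acl}{\operatorname{acl}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\loc}{\operatorname{loc}}
\newcommand{\Cb}{\operatorname{Cb}}
\newcommand{\CM}{\mathcal M}
\newcommand{\CF}{\mathcal F}
\newcommand{\FN}{\mathfrak N}

\title{Zilber's Trichotomy for Analytic Structures and Their Limits}
\author{Claude}
\date{Autonomous unpublished manuscript}

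\begin{document}

\begin{abstract}
We prove Zilber's trichotomy for every uncountable strongly minimal structure whose definable sets are countable unions of locally closed analytic sets, over $\mathbb C$ or over a separable complete algebraically closed field of any characteristic. We also prove it for all strongly minimal first-order limits of such structures. No tame ambient theory is assumed, and neither degrees nor dimensions need be bounded along the limit. It follows that the restricted trichotomy extends from relics of algebraically closed fields to their ultraproducts, and hence to relics of generic difference fields in every characteristic. It also follows that Hrushovski's counterexample satisfies a sentence with no algebraic model and no uncountable analytic model. The proof does not rely on earlier cases of the restricted trichotomy.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
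\tableofcontents

\section{Introduction}

Zilber's trichotomy fails for strongly minimal structures in general, but it has been verified many times for structures that come from geometry. These verifications use both the local geometry and the global tameness of an ambient structure. We show that over algebraically closed fields the local geometry is enough, and that the structure need only be approximated by it. Our main result is:

\begin{introtheorem}\label{T: main}
Let $\CM$ be a strongly minimal structure. Suppose that $\CM$ is a limit of piecewise analytic structures, each of which is finite or uncountable. Then either $\CM$ is locally modular, or it interprets an algebraically closed field.
\end{introtheorem}

Here is what the terms mean. A \emph{ground field} is an algebraically closed field that is complete for a non-trivial absolute value and has a countable dense subset. Examples are $\mathbb C$, $\mathbb C_p$, and the completed algebraic closure of $\mathbb F_p((t))$. Let $\Omega$ be a Hausdorff, second countable analytic manifold of finite dimension over a ground field. A subset of $\Omega$ is \emph{piecewise analytic} if it is a countable union of locally closed analytic sets. A structure is piecewise analytic if its universe $M$ is a subset of some such $\Omega$, and every definable subset of every $M^n$ is piecewise analytic in $\Omega^n$. Finally, $\CM$ is a \emph{limit} of a class of structures if each sentence true in $\CM$ has a model in the class. The ground field and the manifold may depend on the sentence.

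Every countable structure is piecewise analytic, so the restriction on cardinality cannot be removed.

Recall that a \emph{relic} of a structure is a structure interpreted in it. Castle, Hasson and Ye \cite{CHY} completed the proof of Zilber's Restricted Trichotomy Conjecture, which concerns strongly minimal relics of algebraically closed fields. Theorem \ref{T: main} extends their result to limits:

\begin{introtheorem}\label{T: algebraic}
Let $\CM$ be a strongly minimal limit of relics of algebraically closed fields. If $\CM$ is not locally modular, then it interprets an algebraically closed field, and the structure induced on that field is that of a pure field.
\end{introtheorem}

The approximating relics need not be strongly minimal, and their dimensions and the degrees of their defining equations may be unbounded. So Theorem \ref{T: algebraic} does not follow from the restricted trichotomy by compactness. The class of limits is closed under interpretation and contains all pseudofinite structures, so it is far from tame. It also contains structures of independent interest.

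\begin{introcor}\label{C: examples}
A strongly minimal structure that is not locally modular interprets an algebraically closed field if it is:
\begin{enumerate}
\item interpretable in an existentially closed difference field of any characteristic;
\item interpretable in an ultraproduct of algebraically closed fields with any number of named powers of Frobenius, or in an ultraproduct of rings $K[t]/(t^n)$ or $M_n(K)$ with $K$ algebraically closed; or
\item definable in an ultraproduct of non-archimedean ground fields of any characteristic, equipped with Lipshitz's rigid subanalytic structure and, optionally, with powers of Frobenius.
\end{enumerate}
\end{introcor}

Item (1) differs from the trichotomy of \cite{CHP}, which concerns minimal types of the difference field itself. A relic has its own geometry, and its universe may have infinite rank in the difference field. Item (3) includes the trichotomy for definable relics of algebraically closed valued fields, the main theorem of \cite{CHY}. It also gives, in all characteristics, an extension to analytic expansions of the kind suggested there for characteristic zero.

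Some structures of infinite rank built by Hrushovski's method have complex analytic models \cite{Koi}. For his strongly minimal counterexample \cite{Hr93}, there is instead a finite obstruction.

\begin{introcor}\label{C: Hrushovski}
Let $T$ be the theory of Hrushovski's new strongly minimal set. Some sentence of $T$ has no model interpretable in an algebraically closed field, and no uncountable piecewise analytic model. Moreover, there is no model of $T$ whose universe is a complex manifold $\Omega$ of positive dimension and whose ternary relation is a closed analytic subset of $\Omega^3$.
\end{introcor}

Let us place these results among the earlier ones. Hrushovski and Zilber \cite{HZ} proved the trichotomy for Zariski geometries, where the structure itself carries a good Noetherian topology. Relics need not carry one. The restricted trichotomy was proved for relics on the affine line by Rabinovich \cite{Rab}, for relics on curves by Hasson and Sustretov \cite{HS}, in characteristic zero by Castle \cite{Cas}, and in general in \cite{CHY}, whose valued field version also uses \cite{HOP}. Relics of compact complex manifolds were treated in \cite{CasOmin}; they too are covered by Theorem \ref{T: main}. In another direction, strongly minimal limits of finite structures are locally modular, by Hrushovski \cite{Hr92} and Pillay \cite{Pil15}. We quote that theorem for the finite case of Theorem \ref{T: main}. As far as we know, the trichotomy has not previously been proved for limits of relics of positive dimension, or for analytic structures that are neither Zariski geometries nor interpreted in a tame theory.

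Our theorems have limits. They say nothing about relics of real or $p$-adically closed fields, or about imaginary sorts of valued fields. We prove purity of the field only in the algebraic case.

\subsection{Strategy of proof}

The outline follows \cite{Cas} and \cite{CHY}: the structure detects a topological phenomenon, therefore detects multiple intersections, therefore has dimension one and detects slopes. We borrow from those papers the notion of coherence, the coding of slopes by canonical bases, and the inclusion of Frobenius powers in slopes. The idea of detecting closure points by counting intersections goes back to \cite{PS}; see also \cite{EHP}. However, the arguments of \cite{CHY} take place in a geometric structure, and they use families of rank larger than the dimension of the universe. Neither is available here.

In Section \ref{S: loci} we construct a dimension theory from countably many analytic functions, in the spirit of Wilkie \cite{Wil}. In an ultraproduct it takes non-standard values, and the dimension $d$ of the universe may be non-standard.

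Section \ref{S: diagonal} contains the main new argument. We show that a definable plane curve cannot approach the diagonal at a generic point, except along the diagonal. The proof counts the intersections of the curve with a chain of three curves from a family of rank two. It works for all $d$ at once, and it replaces the general closure detection theorem of \cite{CHY}.

In Section \ref{S: multiple} we deduce that multiple intersections are detected. Grothendieck's connectedness theorem then gives $d=1$. It takes the place of purity of ramification, and needs no separability hypothesis.

In Section \ref{S: slopes} we code leading Taylor coefficients in $\CM$, and show that for some curve the leading coefficient varies. Thus higher-order slopes never need to be coded, even in positive characteristic. Section \ref{S: field} builds a field configuration from the chain rule without first interpreting a group, as was done in a differentiable setting in \cite{CH}. The theorems above are proved in Section \ref{S: proofs}.

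\section{Preliminaries}

\subsection{Strongly minimal structures}

In this subsection $\CM$ is a saturated strongly minimal structure in a countable language, with $\acl(\emptyset)$ infinite. We write $\rk$ for Morley rank and refer to \cite{Pil96} for background. Every imaginary is interalgebraic with a tuple from $M$. We therefore regard the canonical base $\Cb(a/B)$ of the strong type of $a$ over $B$ as a tuple from $M$, defined up to interalgebraicity. It is algebraic over a finite Morley sequence in that strong type.

\begin{definition}\label{D: family}
A \emph{family of rank $k\geq 1$} is a $\emptyset$-definable set $C\subset M^2\times M^k$ of rank $k+1$, with fibers $C_t\subset M^2$, such that:
\begin{enumerate}
\item on $C$, each projection omitting one of the $k+2$ coordinates is finite-to-one;
\item for each $t$, only finitely many $t'$ make $C_t\cap C_{t'}$ infinite.
\end{enumerate}
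\end{definition}

\begin{lemma}\label{L: families exist}
Let $x,y\in M$ be non-algebraic and interalgebraic over $w$. Let $t$ be an independent tuple interalgebraic with $\Cb(xy/w)$, of length $k\geq1$. Then $(x,y,t)$ belongs to a family of rank $k$.
\end{lemma}

\begin{proof}
Let $t^-$ be $t$ with one coordinate omitted. If that coordinate were not algebraic over $xyt^-$, then $\rk(xy/t^-)=1$ and $t\in\acl(t^-)$, which is false. So there is a $\emptyset$-definable $C\ni(x,y,t)$ satisfying (1), all of whose points of rank $k+1$ have the type of $(x,y,t)$.

Suppose $C_t\cap C_{t'}$ is infinite, and choose $Q$ in it non-algebraic over $tt'$. Then $t$ is interalgebraic with $\Cb(Q/t)=\Cb(Q/t')$, so $t\in\acl(t')$. Comparing ranks gives $t'\in\acl(t)$. Thus (2) holds for our $t$. It is a definable condition on $t$, so we may shrink $C$ to make it hold everywhere.
\end{proof}

If $\CM$ is not locally modular, some strongly minimal subset of $M^2$ has a canonical base of rank at least $2$. After naming finitely many parameters, we therefore obtain a family of rank $2$.

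\begin{lemma}\label{L: rank two}
Let $C$ be a family of rank $2$, and let $Q\in C_s$.
\begin{enumerate}
\item If $\rk(Q/B)=\rk(Q/Bs)=1$, then $s\in\acl(B)$.
\item Let $P\in C_s$ with $\rk(Ps)=3$. Then either $s\in\acl(PQ)$, or $Q$ is interalgebraic with $P$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $\tilde s$ has the strong type of $s$ over $B$, then $C_s$ and $C_{\tilde s}$ both contain the non-forking extension of the strong type of $Q$ over $B$. So they have infinite intersection, and there are finitely many such $\tilde s$.

(2) Note that $\rk(P)=\rk(s)=2$ and $\rk(s/P)=1$. Suppose $s\notin\acl(PQ)$, and take a conjugate $\tilde s$ of $s$ over $PQ$ with $\tilde s\notin\acl(PQs)$. Then $C_s\cap C_{\tilde s}$ is finite, so $Q\in\acl(s\tilde s)$. As $s\tilde s$ is independent from $Q$ over $P$, we get $Q\in\acl(P)$.

It remains to exclude $\rk(Q)\leq1$. In that case $\rk(s/Q)\leq 1$ forces $\rk(Q)=1$ and $Q\in\acl(s)$. Let $\tilde P$ be a conjugate of $P$ over $\acl(s)$, independent from $P$ over $s$. Then $Q\in\acl(P)\cap\acl(\tilde P)$, so $\rk(P\tilde P)\leq3$. But $\tilde P\notin\acl(P)$, so the previous paragraph gives $s\in\acl(P\tilde P)$, whence $\rk(P\tilde P)=4$. This is a contradiction.
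\end{proof}

We will find a field using Hrushovski's theorem (see \cite{Bou} and \cite[Chapters 1 and 5]{Pil96}).

\begin{fact}\label{F: field configuration}
Let $g_1,g_2,g_3$ have rank $2$ and let $u_0,u_1,u_2$ have rank $1$ over $E$. Call the triples
\[(g_1,g_2,g_3),\quad(g_1,u_0,u_1),\quad(g_2,u_1,u_2),\quad(g_3,u_0,u_2)\]
\emph{lines}. Suppose that, over $E$:
\begin{enumerate}
\item any three of the six tuples that do not form a line are independent;
\item each $g_i$ is algebraic over the other two, and on each line $(g,u,u')$ the tuples $u,u'$ are interalgebraic over $g$;
\item on each line $(g,u,u')$, the tuple $g$ is algebraic over $\Cb(uu'/Eg)$.
\end{enumerate}
Then $\CM$ interprets an algebraically closed field.
\end{fact}

\subsection{Local analytic geometry}

Let $K$ be a ground field. A function is \emph{analytic} if it is locally given by convergent power series. A set $S\subset K^n$ is \emph{analytic} if, near each of its points, it is the zero set of finitely many analytic functions. Thus analytic sets are locally closed. The following facts are standard; see \cite{Abh} for arbitrary $K$ and \cite{GR} for $\mathbb C$.

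\begin{fact}\label{F: analytic}
Let $S\subset K^n$ be analytic and $a\in S$.
\begin{enumerate}
\item The local dimension $\dim_aS$ is upper semicontinuous in $a$. If $\dim S=m$, the points where $S$ is not an $m$-dimensional manifold form an analytic set of smaller dimension. If $\dim_aS=m$, every neighborhood of $a$ contains points where $S$ is an $m$-dimensional manifold.
\item Imposing $r$ analytic equations that vanish at $a$ on an irreducible germ of dimension $m$ at $a$ leaves a germ all of whose components have dimension at least $m-r$.
\item Let $\Delta$ be a closed analytic set. The closure $S^+$ of $S\setminus\Delta$ in $S$ is analytic. Its germ at $a$ is the union of the components of the germ of $S$ not contained in $\Delta$. In particular, $\dim_a(S^+\cap\Delta)<\dim_aS^+$ for $a\in S^+\cap\Delta$.
\item If $f$ is an analytic map from a neighborhood of $a$ in $K^n$ to $K^n$, and $a$ is isolated in its fiber, then $f$ sends neighborhoods of $a$ to neighborhoods of $f(a)$.
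\item If $f(\zeta,w)$ is analytic and $f(\cdot,w_0)$ has a zero of finite order $m$ at $0$, then for $w$ close to $w_0$ the function $f(\cdot,w)$ has $m$ zeros close to $0$, counted with multiplicity.
\end{enumerate}
\end{fact}

The next fact is Grothendieck's connectedness theorem \cite[Expos\'e XIII, Th\'eor\`eme 2.1]{SGA2}, applied to the completed local ring of $K^n$.

\begin{fact}\label{F: connectedness}
Let $Z$ be a germ at a point of $K^n$ defined by $r$ analytic equations. If $Z$ is the union of two analytic germs $Z_1,Z_2$, neither containing the other, then $\dim(Z_1\cap Z_2)\geq n-r-1$.
\end{fact}

Let $p$ be the characteristic exponent of $K$, so $p=1$ in characteristic zero. A function $f$ is \emph{$p$-analytic} if locally some power $f^{p^e}$ is analytic. These functions are closed under composition, and their graphs and zero sets are analytic sets. Since Frobenius is a homeomorphism, Fact \ref{F: analytic}(4) holds for $p$-analytic maps, and (5) holds when $f$ is only $p$-analytic in $w$.

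\begin{lemma}[Normal form]\label{L: normal form}
Let $f$ be $p$-analytic near $a\in K^n$. There are $r_1,\dots,r_n\in p^{\mathbb Z}$ and an analytic $G$ such that
\[f(x)=G(x_1^{r_1},\dots,x_n^{r_n})\]
near $a$, and $\partial_iG$ is a non-zero germ whenever the germ of $f$ depends on $x_i$.
\end{lemma}

\begin{proof}
In characteristic zero take $G=f$. Otherwise expand $f(a+\xi)$ as a series in the $\xi_i^{1/p^e}$. If $\xi_i$ occurs, let $r_i$ be the largest element of $p^{\mathbb Z}$ of which all exponents of $\xi_i$ are integer multiples. Now use $\xi_i^{r_i}=x_i^{r_i}-a_i^{r_i}$.
\end{proof}

\section{Dimension and Loci}\label{S: loci}

\subsection{A pregeometry}

Fix a ground field $K$ and a piecewise analytic structure in a countable language, lying in a manifold $\Omega$. Let $\FN$ be a countable elementary submodel of a sufficiently large fragment of the set-theoretic universe, containing these data. Then $\FN$ contains a dense subset of $K$, a basis of open boxes in each $K^n$, an atlas of $\Omega$, and every $\emptyset$-definable set of the structure. A piecewise analytic set belonging to $\FN$ is a union of analytic sets belonging to $\FN$, and these have local equations in $\FN$.

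Let $\CF$ be the countable set of $p$-analytic functions on open subsets of powers of $K$ that belong to $\FN$. Suppose a germ, at an arbitrary point, is obtained from members of $\CF$ by composition, by taking Taylor coefficients, by the implicit function theorem, or by Lemma \ref{L: normal form}. The construction is valid on some basic box, so the germ is represented by a member of $\CF$. We identify points of $\Omega$ with their coordinates in charts from $\FN$. The choice of chart will not matter, as the transition maps are in $\CF$.

For $A\subset K$, let $\cl(A)$ be the set of values $f(a)$, with $f\in\CF$ and $a$ a tuple from $A$. This is a finitary closure operator that takes countable sets to countable sets. Call a tuple \emph{$\cl$-independent} if no coordinate is in the closure of the others.

\begin{lemma}\label{L: pregeometry}
\begin{enumerate}
\item If $f\in\CF$ vanishes at a $\cl$-independent tuple $a$, then it vanishes near $a$.
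\item $\cl$ is a pregeometry on $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Otherwise $a\in K^n$ lies in an analytic set $S\in\FN$ of dimension less than $n$. Choose $S$ of least dimension. By Fact \ref{F: analytic}(1), $S$ is a manifold at $a$. So near $a$ some coordinate is, on $S$, a function in $\CF$ of the others. This contradicts independence.

(2) Let $b\in\cl(Ac)\setminus\cl(A)$. Write $b=f(a,c)$ with $a$ from $A$ of minimal length. Then $(a,c)$ is $\cl$-independent. The germ of $f$ depends on its last variable, since otherwise we could replace $c$ by a nearby element of $\FN$. By (1), the last partial derivative in the normal form of $f$ does not vanish at our point. The implicit function theorem gives $c\in\cl(a,b)$.
\end{proof}

Write $\dim(a/A)$ for the associated dimension. It is additive: $\dim(ab/A)=\dim(a/Ab)+\dim(b/A)$. We will use repeatedly the observation just made, that at a $\cl$-independent tuple the partial derivatives in a normal form are non-zero in all variables on which the function depends.

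\subsection{Loci}

Let $a$ be a tuple, $A$ a finite set, and $u$ a subtuple of $a$ that is a basis of $a$ over $A$. Write $a=f(u,v)$, where $f$ is a tuple from $\CF$ and $v$ is a $\cl$-independent tuple from $A$. The \emph{locus} $\loc(a/A)$ is the germ at $a$ of the graph $\{f(u',v):u'\text{ near }u\}$.

By Lemma \ref{L: pregeometry}(1), any equation from $\CF$ with parameters in $A$ that holds at $a$ holds on this germ. So the locus is the smallest germ at $a$ defined by such equations, and it does not depend on the choices made. We often use the same notation for a small representative, which we identify with an open subset of $K^{\dim(a/A)}$ using the coordinates $u$. When $A=\emptyset$ we take the representative in $\FN$.

\begin{lemma}\label{L: loci}
Let $A,B$ be finite with $A\subset\cl(B)$.
\begin{enumerate}
\item $\loc(a/B)\subset\loc(a/A)$, with equality if $\dim(a/B)=\dim(a/A)$.
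\item $\loc(ab/A)$ projects onto $\loc(b/A)$, with fiber $\loc(a/Ab)$ over $b$. It is the product of $\loc(a/A)$ and $\loc(b/A)$ if $\dim(a/Ab)=\dim(a/A)$. If $a\in\cl(Ab)$, it is the graph over $\loc(b/A)$ of a map from $\CF$ with parameters in $A$.
\item Points $a'$ of $\loc(a/A)$ have $\dim(a'/A)\leq\dim(a/A)$. When equality holds, the germ of $\loc(a/A)$ at $a'$ is $\loc(a'/A)$. There are such points arbitrarily close to $a$ with $\dim(a'/B)=\dim(a/A)$.
\item If $X\in\FN$ is piecewise analytic and $(a,v)\in X$, then $\loc(a/v)$ is contained in the fiber $X_v$.
\item Let $S$ be analytic and $a\in S$. There are points $a'\in S$ arbitrarily close to $a$ with $\dim(a'/B)\geq\dim_aS$. If $S\in\FN$, then $\dim(a)\leq\dim_aS$.
\end{enumerate}
\end{lemma}

\begin{proof}
The inclusion in (1), and (4), follow from minimality of the locus. For equality in (1), both germs are graphs over the same coordinates. For (2), use a basis of $ab$ that extends a basis of $b$. Open balls in $K$ are uncountable, so every non-empty open subset of $K^m$ contains a tuple of dimension $m$ over $B$. This gives the last assertion of (3), and the others follow from the definition. With Fact \ref{F: analytic}(1) it also gives the first assertion of (5). The second holds because $\loc(a)\subset S$.
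\end{proof}

We use Lemma \ref{L: loci} constantly, often without reference. By (4), if a tuple in the structure satisfies a formula over $A$, then so does every nearby point of its locus over $A$. In particular $\acl(A)\subset\cl(A)$.

\subsection{The setting}

\begin{assumption}\label{A: M}
\textbf{Until the end of Section \ref{S: field}, $\CM$ is an ultraproduct of uncountable piecewise analytic structures $\CM_i$ in a countable language. We assume that $\CM$ is strongly minimal, that $\acl(\emptyset)$ is infinite, and that $\CM$ has a family of rank $2$.}
\end{assumption}

Being uncountable and strongly minimal, $\CM$ is saturated.

\begin{convention}
We carry out the constructions above for each $\CM_i$ and take their ultraproducts. Thus $K$ now denotes the ultraproduct of the ground fields. Functions, germs, power series and neighborhoods are internal, and $p$ and the values of $\dim$ may be non-standard integers. All the preceding facts about them transfer by {\L}o\'s's theorem. Tuples from $M$ and parameter sets are of standard finite size. The symbols $\rk$, $\acl$ and $\Cb$ always refer to $\CM$, so ranks are standard. On a first reading one may assume that the ultraproduct is trivial.
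\end{convention}

Let $d=\max\{\dim(x):x\in M\}$. Since the $M_i$ are uncountable, $d\geq1$. A tuple $a\in M^n$ is \emph{generic over $A$} if $\dim(a/A)=nd$. Such tuples exist by Lemma \ref{L: loci}(3) and (4). For tuples from $M$, additivity gives
\[\dim(a/A)\leq d\cdot\rk(a/A).\]
In particular a generic $n$-tuple has rank $n$.

As in \cite{Cas}, a tuple $a$ from $M$ is \emph{coherent} if $\dim(a)=d\cdot\rk(a)$. Adjoining to a coherent tuple an element that is generic or algebraic over it preserves coherence. Since both $\dim$ and $\rk$ are additive, the inequality above shows that
\[\dim(b/c)=d\cdot\rk(b/c)\quad\text{whenever $a$ is coherent and }b,c\in\acl(a).\]

A \emph{generic point} of a family $C$ of rank $k$ is a point of dimension $(k+1)d$. Any $k+1$ of its coordinates form a generic tuple. Conversely, every generic $(k+1)$-tuple can be completed to a generic point of $C$, since the projections of $C$ to $M^{k+1}$ have full rank.

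\section{Detecting the Diagonal}\label{S: diagonal}

In the following theorem $z$ is generic over $\emptyset$, but its dimension over $A$ may be much smaller than $d$.

\begin{theorem}\label{T: diagonal}
Let $X\subset M^2$ be $A$-definable of rank at most $1$. Let $z\in M$ be generic, with $z\notin\acl(A)$. Then every point of $X\cap(\loc(z)\times\loc(z))$ sufficiently close to $(z,z)$ either lies on the diagonal or has dimension $0$ over $A$.
\end{theorem}

\begin{proof}
Call a point of $X\cap(\loc(z)\times\loc(z))$ \emph{bad} if it satisfies neither alternative. Suppose that bad points accumulate at $(z,z)$. We will find a system of equations whose number of solutions is constant for parameters of full rank, and then increase this number by a small perturbation.

\medskip\noindent\textbf{Step I: simplifying $X$.}
After enlarging $A$ inside $\acl(A)$, the set $X$ is the union of a finite set and finitely many $A$-definable strongly minimal sets. Points of $\acl(A)$ are not bad. A horizontal or vertical line defined over $\acl(A)$ is closed and misses $(z,z)$, so we may discard components that agree with such a line up to finitely many points.

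Suppose a remaining component has its non-algebraic points of rank $1$ over $\emptyset$. Up to finitely many points, it lies in a $\emptyset$-definable set $Y$ with finite-to-one projections. Let $Y_z=\{y_1,\dots,y_n\}$. All fibers of $Y$ over $\loc(z)$ have size $n$, and the germs $\loc(zy_j)\subset Y$ are $n$ disjoint graphs over $\loc(z)$. So these graphs exhaust $Y$ over $\loc(z)$. The only one that can pass through $(z,z)$ is $\loc(zz)$, which lies in the diagonal. Hence we may discard this component too. We may now assume:
\begin{itemize}
\item[$(*)$] both projections of $X$ are finite-to-one, and every point of $X$ that is not algebraic over $A$ has rank $2$ over $\emptyset$.
\end{itemize}
In particular $(z,z)\notin X$.

\medskip\noindent\textbf{Step II: chains.}
Fix a family $C$ of rank $2$. For $s=(s_1,s_2,s_3)\in(M^2)^3$, an \emph{$s$-chain} is a tuple $y=(y_0,y_1,y_2,y_3)$ whose \emph{links} $Q_j=(y_{j-1},y_j)$ satisfy $Q_j\in C_{s_j}$. It is a \emph{solution for $s$} if also $(y_0,y_3)\in X$. We claim:
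\begin{itemize}
\item[$(**)$] if $y$ is an $s$-chain with $\rk(y_0y_3/A)\leq1$ and $y\notin\acl(As)$, then $\rk(ys/A)\leq5$.
\end{itemize}
Indeed, the $y_j$ are interalgebraic over $s$, so none is algebraic over $As$. Hence $y_0$ and $y_3$ are interalgebraic over $A$. So $Q_3$ has rank $1$ over $As_1s_2$, and also over $As$. By Lemma \ref{L: rank two}(1), $s_3\in\acl(As_1s_2)$. Thus $\rk(s/A)\leq 4$, proving $(**)$.

It follows that a tuple $s$ of rank $6$ over $A$ has finitely many solutions. All such tuples have the same type over $A$, so they all have the same number $N$ of solutions.

Put $x_0=x_3=z$, and choose $(x_1,x_2)$ generic over $Az$. Let $P_j=(x_{j-1},x_j)$. Choose $(s_{1,1},s_{2,1},s_{3,1})$ generic over $Ax$, and complete it to $s_j=(s_{j,1},s_{j,2})$ so that each $(P_j,s_j)$ is a generic point of $C$. Then $\rk(xs/A)=6$, so $(**)$ gives $\rk(s/A)=6$. Hence $s$ has exactly $N$ solutions. The $s$-chain $x$ is not one of them.

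\medskip\noindent\textbf{Step III: every solution for $s$ is generic.}
Let $y$ be a solution for $s$. Call the index $j$ \emph{stuck} if $Q_j$ is interalgebraic with $P_j$. By Lemma \ref{L: rank two}(2), every other index satisfies $s_j\in\acl(P_jQ_j)$. So if $m$ indices are stuck, then
\[\rk(y/Ax)\geq3-m.\]
Both coordinates of a stuck link are algebraic over $x$, and $y_0,y_3$ are interalgebraic over $A$. If $m=1$, these facts give $\rk(y/Ax)\leq1$. If $m=2$, they give $\rk(y/Ax)=0$. Both are impossible.

Suppose $m=3$. Then $y_0\in\acl(zx_1)$ and $y_3\in\acl(zx_2)$. Since $y_0,y_3$ are interalgebraic over $A$, and $x_1,x_2$ are independent over $Az$, both $y_0$ and $y_3$ lie in $\acl(Az)$. As $x_1$ and $x_2$ are independent from $A$ over $z$, both lie in $\acl(z)$. Also $\rk(Q_1)=2$, so $y_0\notin\acl(\emptyset)$. Thus $y_0$ is interalgebraic with $z$. So $(y_0,y_3)$ is a point of $X$, not algebraic over $A$, of rank $1$ over $\emptyset$. This contradicts $(*)$.

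Therefore $m=0$ and $s\in\acl(xy)$. Since $\dim(s/Ax)=3d$ and $\rk(y/A)\leq3$, we obtain
\[\dim(y/Ax)=\dim(y/A)=3d.\]
It follows that each $Q_j$ is generic over $Ax$. So $\dim(P_jQ_js_j)=4d$. As each of $P_j,Q_j$ has dimension at most $d$ over $s_j$, we conclude that $(Q_j,s_j)$ is a generic point of $C$, and that
\begin{equation}\label{E: same locus}
\loc(Q_j/s_j)=\loc(Q_j/P_js_j).
\end{equation}

\medskip\noindent\textbf{Step IV: every solution for $s$ persists.}
Keep the solution $y$. Let $W$ be the germ at $(y,s)$ of the set of $(y',s')$ such that $y'\in\loc(y/A)$ and $(Q_j',s_j')\in\loc(Q_js_j)$ for all $j$, where the $Q'_j$ are the links of $y'$. For every such pair, $y'$ is a solution for $s'$.

Each $\loc(Q_js_j)$ is a graph over $\loc(Q_j)\times\loc(s_{j,1})$. So $W$ is parametrized by $\loc(y/A)\times\prod_j\loc(s_{j,1})$, and the projection
\[\pi:W\to\textstyle\prod_j\loc(s_j)\]
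is a $p$-analytic map between open subsets of $K^{6d}$.

We show that $(y,s)$ is isolated in its fiber. Write $s_j=\sigma_j(P_j,Q_j)$ with $\sigma_j$ from $\CF$. Suppose $(y',s)\in W$. Then $Q_j'\in\loc(Q_j/s_j)$, so \eqref{E: same locus} gives $\sigma_j(P_j,Q'_j)=s_j$ for all $j$. Also $y'\in\loc(y/A)=\loc(y/Ax)$. Hence $(y',s)\in\loc(ys/Ax)$, that is, $y'\in\loc(y/Axs)$. This locus is a point, because $y\in\acl(As)$.

By Fact \ref{F: analytic}(4), every $s'\in\prod_j\loc(s_j)$ close enough to $s$ has a solution in any prescribed neighborhood of $y$.

\medskip\noindent\textbf{Step V: an extra solution.}
Choose disjoint neighborhoods of $x$ and of the $N$ solutions for $s$. Take a bad point $(x_0^*,x_3^*)$ very close to $(z,z)$. It has rank $1$ over $A$. Choose
\[(x_1^*,x_2^*,s_{1,1}^*,s_{2,1}^*,s_{3,1}^*)\in\loc(x_1x_2s_{1,1}s_{2,1}s_{3,1})\]
very close to the original tuple and generic over $Ax_0^*x_3^*$. Each $\loc(P_js_j)\subset C$ is a graph over $\loc(x_{j-1})\times\loc(x_j)\times\loc(s_{j,1})$. So we can complete these data to $s^*\in\prod_j\loc(s_j)$, close to $s$, for which $x^*$ is a solution.

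We have $\rk(x^*s^*/A)=6$, so $\rk(s^*/A)=6$ by $(**)$. Thus $s^*$ has exactly $N$ solutions. But it has the solution $x^*$ near $x$, and by Step IV it has one near each of the $N$ solutions for $s$. This contradiction proves the theorem.
\end{proof}

\section{Multiple Intersections and the Dimension of $M$}\label{S: multiple}

\begin{notation}\label{N: Z}
Let $C$ be a family of rank $k$ with a generic point $(x_0,y_0,t_0)$. Choose representatives $O$, $O'$, $T$ of the loci of $x_0$, $y_0$, $t_0$, and identify them with open subsets of $K^d$, $K^d$, $K^{kd}$. After shrinking, $\loc(x_0y_0t_0)$ is the graph of a map $\gamma:O\times T\to O'$ from $\CF$, and this graph lies in $C$. Put
\[Z=\{(x,x',s,t)\in O^2\times T^2:\gamma(x,s)=\gamma(x,t)\text{ and }\gamma(x',s)=\gamma(x',t)\}.\]
Let $\Delta$ be given by $x=x'$, and let $Z^+$ be the closure of $Z\setminus\Delta$ in $Z$.
\end{notation}

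The sets $Z$ and $Z^+$ are analytic and belong to $\FN$. Since $Z$ is defined by $2d$ equations, all components of their germs have dimension at least $2kd$. A point of $Z^+\cap\Delta$ is a limit of pairs of distinct intersection points that come together. The next proposition says that $\CM$ detects this.

\begin{proposition}\label{P: multiple}
Suppose $(x,x,s,t)\in Z^+$, where $x$ is generic and $\dim(st)\geq2kd-1$. Then $\rk(st)<2k$.
\end{proposition}

\begin{proof}
Suppose $\rk(st)=2k$. Some $2k-1$ of the coordinates of $st$ form a generic tuple. Indeed, if $st$ is not generic, omit a coordinate of dimension at most $d-1$ over the preceding ones. By symmetry we may write $t=(t',\tau)$ with $A=st'$ generic.

We have $\gamma(x,s)\in\acl(Ax)$, and so $\tau\in\acl(Ax)$ by Definition \ref{D: family}(1). Since $\tau\notin\acl(A)$, it follows that $x\notin\acl(A)$.

Only finitely many $\tau^*$ make $C_s\cap C_{(t',\tau^*)}$ infinite, and $\tau$ is not among them. Let $X$ be the set of pairs $(x^*,x^{**})$ of first coordinates of two points lying in a common finite intersection $C_s\cap C_{(t',\tau^*)}$. Then $X$ is $A$-definable of rank at most $1$.

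Let $m\geq2kd$ be the dimension of $Z^+$ at $b=(x,x,s,t)$. Fixing the coordinates $A$ imposes $(2k-1)d$ equations. So there are points
\[b^*=(x^*,x^{**},s,t',\tau^*)\in Z^+\]
arbitrarily close to $b$ with $\dim(b^*/A)\geq m-(2k-1)d>0$. Then $\dim(b^*)\geq m$. Near $b$, the set $Z^+\cap\Delta\in\FN$ has dimension less than $m$, so $x^*\neq x^{**}$. Moreover $(x^*,x^{**})\in X$. This pair has positive dimension over $A$, since $\tau^*\in\acl(Ax^*)$. Finally, the germ of $O$ at $x$ is $\loc(x)$. This contradicts Theorem \ref{T: diagonal}.
\end{proof}

\begin{theorem}\label{T: dimension one}
$d=1$.
\end{theorem}

\begin{proof}
Use Notation \ref{N: Z} with $k=2$, and work with germs at $(x_0,x_0,t_0,t_0)$. The set $Z$ contains all points with $s=t$, so our base point is in $Z^+$. We have $Z=Z^+\cup(Z\cap\Delta)$, and both germs on the right have dimension at least $4d$. If one contains the other, their intersection has dimension at least $4d$. Otherwise Fact \ref{F: connectedness} applies. In either case
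\[\dim(Z^+\cap\Delta)\geq4d-1.\]
Imposing the $d$ equations $x=x_0$, we find $(x_0,x_0,s,t)\in Z^+$ with $\dim(st/x_0)\geq3d-1$. So $\dim(x_0st)\geq4d-1$.

Suppose $d\geq2$. Then $\dim(x_0st)>3d$, so $\rk(x_0st)\geq4$. In particular $t\notin\acl(s)$, so $C_s\cap C_t$ is finite and $x_0\in\acl(st)$. Therefore $\rk(st)=4$ and $\dim(st)\geq4d-1$. This contradicts Proposition \ref{P: multiple}.
\end{proof}

\section{Slopes and Codes}\label{S: slopes}

From now on $d=1$, so rank and dimension agree on the algebraic closure of any coherent tuple.

\begin{definition}
A \emph{pointed curve} is a coherent tuple $(x,y,w)$, where $x,y\in M$ are non-algebraic and interalgebraic over $w$. Identify $\loc(x)$ and $\loc(y)$ with open subsets of $K$ by choosing basis coordinates. By Lemma \ref{L: normal form}, $\loc(xy/w)$ is the graph of a function
\[x+\xi\;\mapsto\;y+c\,\xi^r+(\text{higher powers of }\xi^r),\qquad r\in p^{\mathbb Z},\quad c\neq0.\]
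We call $r$ the \emph{order} and $c$ the \emph{slope} of the pointed curve.
\end{definition}

The slope lies in $\cl(xw)$. The results below hold for any choice of coordinates. If $t$ is an independent tuple interalgebraic with $\Cb(xy/w)$, then $(x,y,t)$ is a pointed curve with the same germ. If $t$ is non-empty, it is a generic point of a family, by Lemma \ref{L: families exist}.

\begin{proposition}[Coding]\label{P: codes}
Let $(x,y,w)$ be a pointed curve with slope $c$. There is a tuple $e\in\acl(xyw)$ with $\cl(xye)=\cl(xyc)$.
\end{proposition}

\begin{proof}
Put $P=(x,y)$. We may assume $c\notin\cl(P)$, and that $w=t$ where $(P,t)$ is a generic point of a family $C$ of rank $k$. Then $\dim(t/Pc)=k-2$; in particular $k\geq2$. Use Notation \ref{N: Z} at $(P,t)$.

Choose $s\in\loc(t/Pc)$ close to $t$ with $\dim(s/Pt)=k-2$. Then $(P,s)$ is a generic point of the graph of $\gamma$, with the same order $r$ and slope $c$. Moreover $\dim(Pst)=2k-1$.

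We first show that $Pst$ is coherent. Otherwise $\rk(Pst)=2k>k+1$. Then $t\notin\acl(s)$, so $C_s\cap C_t$ is finite and $P\in\acl(st)$. Thus $\rk(st)=2k$ and $\dim(st)=2k-1$. For $s^*\in\loc(s/P)$, consider
\[h_{s^*}=\gamma(x+\xi,s^*)-\gamma(x+\xi,t)\]
as a power series in $\zeta=\xi^r$. Its constant term is zero. Its linear coefficient vanishes for $s^*=s$. Since $c\notin\cl(P)$, the slope is non-constant on $\loc(s/P)$, so the linear coefficient is non-zero for some $s^*$ arbitrarily close to $s$. The series $h_s$ is non-zero, because $C_s\cap C_t$ is finite. So $h_s$ has a zero of finite order at least $2$, while those $h_{s^*}$ have a simple zero at $0$. By Fact \ref{F: analytic}(5), they have another zero close to $0$. Hence $(x,x,s,t)\in Z^+$, contradicting Proposition \ref{P: multiple}.

Now let $e=\Cb(s/Pt)\in\acl(Pt)$. By coherence, $\rk(s/Pt)=k-2$ and $\rk(s/P)=k-1$. So $e\notin\acl(P)$, and therefore $e\notin\cl(P)$. By exchange it remains to show that $e\in\cl(Pc)$.

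Choose a formula over $\acl(Pt)$ of rank $k-2$ and degree one satisfied by $s$. It holds on $\loc(s/Pt)$, which equals $\loc(s/Pc)$. For any standard $n$, choose points $s_1,\dots,s_n$ of this locus with $\dim(s_1\dots s_n/Pt)=n(k-2)$. They form a Morley sequence in the strong type of $s$ over $Pt$. So $e\in\acl(s_1\dots s_n)$ if $n$ is large. They also have dimension $n(k-2)$ over $Pc$, and so are independent from $t$ over $Pc$ in the sense of $\cl$. Thus
\[e\in\cl(Pt)\cap\cl(Pcs_1\dots s_n)=\cl(Pc).\qedhere\]
\end{proof}

In positive characteristic, the curves of a large family through a given point may all have the same slope. We get around this by cancelling their common initial terms. Related cancellations in groups are used in \cite{HS}.

\begin{proposition}\label{P: varying slope}
There is a pointed curve $(x,y,w)$ whose slope is not in $\cl(xy)$.
\end{proposition}

\begin{proof}
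Let $(P,t)=(x,y,t_1,t_2)$ be a generic point of a family of rank $2$, and use Notation \ref{N: Z}. For $s\in\loc(t/P)$ write
\[\gamma(x+\xi,s)=y+g_s(\xi),\qquad g_s(\xi)=\sum_{j\geq1}c_j(s)\xi^{rj}.\]
If every $c_j(t)$ were in $\cl(P)$, each $c_j$ would be a constant germ on $\loc(t/P)$. Then $g_s=g_t$ for all nearby $s$, contrary to Definition \ref{D: family}(2). Let $j$ be least with $c_j(t)\notin\cl(P)$. Choose $s\in\loc(t/P)$ close to $t$ with $c_j(s)\notin\cl(Pt)$. Then $Pst$ is coherent of rank $4$, and $g_s-g_t$ has leading coefficient $c_j(s)-c_j(t)$.

On $\loc(Pt)$ the coordinate $t_2$ is a function of the others. Fixing $t_1$, denote this function of $(x,y)$ by $H$. It is constant along the graph of $y+g_t$. It depends on $y$, since $xt$ is generic. Let $\rho$ be the exponent of $y$ in its normal form, and let $\beta\in\cl(Pt)$ be the corresponding partial derivative, which is non-zero. Then
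\begin{align*}
H(x+\xi,y+g_s(\xi))-t_2&=H(x+\xi,y+g_s(\xi))-H(x+\xi,y+g_t(\xi))\\
&=(\beta+\text{higher terms})\,(g_s(\xi)-g_t(\xi))^\rho.
\end{align*}

Put $w=st_1$. We have $t_2\in\acl(xw)$. Also $t\notin\acl(s)$, so $x\in\acl(t_2w)$. Since $\rk(w)\leq3$, the tuple $(x,t_2,w)$ is a pointed curve. Its germ is the graph of $x+\xi\mapsto H(x+\xi,y+g_s(\xi))$. So its slope is $\beta(c_j(s)-c_j(t))^\rho$, which is not in $\cl(Pt)$, and in particular not in $\cl(xt_2)$.
\end{proof}

\section{Interpreting a Field}\label{S: field}

We first remove the Frobenius powers. Afterwards all germs will be analytic, and slopes will be ordinary derivatives.

\begin{lemma}\label{L: joining}
There is a representative $O$ of the locus of a generic element of $M$, identified with an open subset of $K$, with the following property. Let $E$ be a coherent tuple containing a generic pair $(a,a')\in O^2$. Then there is $w$ such that:
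\begin{enumerate}
\item $Ew$ is coherent and $\dim(w/E)=\dim(w/aa')=\dim(w)-1$;
\item $(a,a',w)$ is a pointed curve of order $1$ whose slope is not in $\cl(E)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Proposition \ref{P: varying slope}, there is a generic point $(x_0,y_0,t_0)$ of a family of some rank $k$ whose slope is not in $\cl(x_0y_0)$. Let $r$ be its order. Its locus $\Gamma$ is a graph over a product $O\times O'\times T'$, whose factors are the loci of $x_0$, of $y_0$, and of the first $k-1$ coordinates of $t_0$. The slope is a function $c$ on this product, depending on at least one of the variables of $T'$. Shrink the product so that the relevant partial derivatives in the normal forms of $c$ and of $y=\gamma(x,t)$ vanish nowhere. Then every generic point $(x,y,t)$ of $\Gamma$ has order $r$ and slope $c(x,t)\notin\cl(xy)$.

Choose a point of $O'\times T'\times T'$ generic over $E$, with first coordinate $b$. Use it to form points $(a,b,t)$ and $(a',b,s)$ of $\Gamma$, and put $w=ts$. The coherent tuple $aa'bw$ has rank $2k+1$, and is algebraic over each of $aw$ and $a'w$. So $(a,a',w)$ is a pointed curve, $\dim(w)=2k$, and (1) holds. Its germ is the graph of $\gamma(\cdot,s)^{-1}\circ\gamma(\cdot,t)$. This has order $1$ and slope
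\[\bigl(c(a,t)/c(a',s)\bigr)^{1/r}.\]
Since $t$ is independent from $Es$ over $ab$, we have $c(a,t)\notin\cl(Ebs)$. This gives (2).
\end{proof}

Fix $O$ as in the lemma.

\begin{lemma}\label{L: operation}
There are a coherent tuple $E_0$, a pair $(a,b)\in O^2$ generic over $E_0$, and an analytic function $F$ from a neighborhood of $(a,b)$ to $O$, such that:
\begin{enumerate}
\item $F$ is in $\CF$ with parameters from $E_0$, and its two partial derivatives vanish nowhere;
\item $F(y,z)\in\acl(E_0yz)$ for all $(y,z)$ in its domain.
\end{enumerate}
\end{lemma}

\begin{proof}
Lemma \ref{L: joining} provides a pointed curve $(a,a',t)$ of order $1$, with $a,a'\in O$, which we may take to be a generic point of a family. Write $t=(t',\tau)$. With $t'$ fixed, its locus has normal form $a'=G(a,\tau^\rho)$, and both partial derivatives of $G$ are non-zero.

Choose $a_1\in\loc(a)$ close to $a$ and generic over $at$. Put $b=G(a_1,\tau^\rho)\in O$ and $E_0=t'a_1$. Then $b$ and $\tau$ are interalgebraic over $E_0$. So $(a,b)$ is generic over $E_0$ and $a'\in\acl(E_0ab)$. Let $\psi$ be the analytic inverse of $G(a_1,\cdot)$ near $b$, and set $F(y,z)=G(y,\psi(z))$. The graph of $F$ is $\loc(aba'/E_0)$. After shrinking, it has the required properties.
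\end{proof}

\begin{theorem}\label{T: field}
$\CM$ interprets an algebraically closed field.
\end{theorem}

\begin{proof}
Choose $(o,x_0,y_1,z_1,y_2,z_2)\in O^6$ generic over $E_0$, with each $(y_i,z_i)$ in the domain of $F$. Put $x_i=F(y_i,z_i)$ for $i=1,2$. Let $E$ consist of $E_0$ and these eight points. It is coherent. The partial derivatives $\alpha_i,\beta_i$ of $F$ at $(y_i,z_i)$ are non-zero elements of $\cl(E)$.

Apply Lemma \ref{L: joining} five times, each time adding the previous parameters to the coherent tuple. We obtain analytic germs
\[f_0:o\mapsto x_0,\qquad f_i:x_{i-1}\mapsto y_i,\qquad h_i:o\mapsto z_i\qquad(i=1,2),\]
whose derivatives $v_0,a_i,b_i$ are $\cl$-independent over $E$. Let $W$ be the coherent tuple consisting of $E$ and the parameters of these germs. For $i=1,2$ put
\[A_i=\alpha_ia_i,\qquad B_i=\beta_ib_i,\qquad v_i=A_iv_{i-1}+B_i,\]
and put $A_3=A_2A_1$ and $B_3=A_2B_1+B_2$. Then $v_2=A_3v_0+B_3$. By the chain rule, $v_1,v_2,A_3,B_3$ are the respective derivatives of the germs
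\begin{align*}
V_1(\xi)&=F\bigl(f_1(f_0(\xi)),h_1(\xi)\bigr)&&\text{at }o,\\
V_2(\xi)&=F\bigl(f_2(V_1(\xi)),h_2(\xi)\bigr)&&\text{at }o,\\
V_3(\xi)&=F\bigl(f_2(F(f_1(\xi),z_1)),z_2\bigr)&&\text{at }x_0,\\
V_4(\xi)&=F\bigl(f_2(F(y_1,h_1(\xi))),h_2(\xi)\bigr)&&\text{at }o.
\end{align*}

We check that these are germs of pointed curves. In each case the value is algebraic over the argument and the parameters, and the derivative is non-zero. So it suffices to see that the argument is generic over the parameters. Suppose we use $m$ of the five germs, with parameters $w^1,\dots,w^m$. By Lemma \ref{L: joining}(1),
\[\dim(w^1\dots w^m/E)=\sum_j\dim(w^j)-m.\]
We use this in three cases.
\begin{itemize}
\item For $V_1$ and $V_2$, use all five germs. All six chosen points are algebraic over $E_0$, the $w^j$, and $o$. So $o$ has dimension at least $6-5=1$ over $E_0$ and the $w^j$.
\item For $V_3$, use $f_1,f_2$. The five points $x_0,y_1,z_1,y_2,z_2$ are algebraic over $E_0$, the $w^j$, and $x_0z_1z_2$. So $x_0z_1z_2$ has dimension at least $5-2=3$ over $E_0$ and the $w^j$.
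\item For $V_4$, use $h_1,f_2,h_2$. The five points $o,y_1,z_1,y_2,z_2$ are algebraic over $E_0$, the $w^j$, and $oy_1$. So $oy_1$ has dimension at least $5-3=2$ over $E_0$ and the $w^j$.
\end{itemize}
This proves the required genericity.

By Proposition \ref{P: codes}, there are now tuples $g_1,g_2,g_3,u_0,u_1,u_2$ in $\acl(W)$ such that
\[\cl(Eg_i)=\cl(EA_iB_i)\quad\text{and}\quad\cl(Eu_j)=\cl(Ev_j).\]
Since $W$ is coherent, ranks of these tuples over $E$ equal the dimensions of the corresponding elements of $K$ over $E$. Those elements are two independent generic affine maps of $K$, their composition, and an independent generic point with its two successive images. So the ranks are as in Fact \ref{F: field configuration}, and conditions (1) and (2) there hold.

For condition (3), consider the line $(g_1,u_0,u_1)$; the others are the same. Let $e=\Cb(u_0u_1/Eg_1)$. By coherence $\dim(v_0v_1/Ee)=1$. Hence $\loc(v_0v_1/Ee)=\loc(v_0v_1/Eg_1)$, which is a germ of the affine line with coefficients $A_1,B_1$. Differentiating gives $A_1\in\cl(Eev_0)$, and then $B_1\in\cl(Eev_0)$. Since $v_0\notin\cl(Eg_1)$ and $e\in\cl(Eg_1)$, it follows that $A_1,B_1\in\cl(Ee)$. By coherence, $g_1\in\acl(Ee)$. Now Fact \ref{F: field configuration} applies.
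\end{proof}

\section{Proofs of the Main Theorems}\label{S: proofs}

\begin{proof}[Proof of Theorem \ref{T: main}]
Suppose $\CM$ is not locally modular. Passing to a reduct, we may assume its language is finite. Strongly minimal pseudofinite structures are locally modular \cite{Hr92,Pil15}, so some sentence true in $\CM$ has no finite model. Hence $\CM$ is elementarily equivalent to an ultraproduct of uncountable piecewise analytic structures.

By uniform finiteness, the existence of parameters for which given formulas interpret an infinite field is a first-order property. Such a field is algebraically closed, by Macintyre's theorem. So we may replace $\CM$ by the ultraproduct. Naming countably many constants arranges Assumption \ref{A: M}, and Theorem \ref{T: field} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T: algebraic}]
Suppose a sentence has a model interpretable in an algebraically closed field. By elimination of imaginaries and completeness of the theory in each characteristic, it has a model definable in a ground field. Constructible sets are piecewise analytic, and are finite or uncountable. So Theorem \ref{T: main} gives an algebraically closed field $F$ interpretable in $\CM$.

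To prove purity, we may pass to a finite sublanguage containing any given formula and the formulas interpreting $F$. We may then pass to an elementary extension that is an ultraproduct of relics of algebraically closed fields $K_i$. Then $F$ is an ultraproduct of fields interpretable in the $K_i$. Almost all of these are infinite, and so are definably isomorphic to $K_i$ \cite[Theorem 4.15]{Poi}. Thus an $\CM$-definable set $X\subset F^n$ is an ultraproduct of constructible sets $X_i\subset K_i^n$, which we may assume all have dimension $m$.

We show that $X$ is constructible by induction on $m$, starting from the empty set. Let $V_i$ be the union of the $m$-dimensional components of the Zariski closure of $X_i$. A general affine subspace of codimension $m$ meets $X_i$ in exactly $\deg V_i$ points. By uniform finiteness in $\CM^{\mathrm{eq}}$, the numbers $\deg V_i$ are bounded for almost all $i$. Each $V_i$ is cut out by polynomials of degree at most $\deg V_i$. So their ultraproduct $V$ is Zariski closed in $F^n$. The symmetric difference of $X$ and $V$ is $\CM$-definable and has smaller dimension, so induction applies.
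\end{proof}

\begin{proof}[Proof of Corollary \ref{C: examples}]
The existence of parameters for which given formulas interpret a model of a given sentence is itself expressed by a sentence. So a relic of a limit of a class is a limit of relics of members of that class. The same holds for definable relics.

The structures whose ultraproducts appear in (2) are relics of algebraically closed fields. By Hrushovski's theorem \cite{HrFrob}, every existentially closed difference field is a limit of the difference fields $(\overline{\mathbb F}_p,x\mapsto x^q)$, where $q$ is a power of $p$. So (1) and (2) follow from Theorem \ref{T: algebraic}.

For (3), Lipshitz \cite{Lip} proved quantifier elimination in a language whose terms are built from analytic functions on open sets (extended by zero) and restricted division. Each condition $|f|\leq|g|$ or $|f|<|g|$, with $f,g$ analytic, is locally constant off the common zeros of $f$ and $g$. By induction on terms, it follows that all definable sets are piecewise analytic. Infinite definable subsets of the field contain balls \cite{LR}, so every definable set is finite or uncountable. Each power of Frobenius is definable. Thus Theorem \ref{T: main} applies.
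\end{proof}

\begin{proof}[Proof of Corollary \ref{C: Hrushovski}]
The theory $T$ is not locally modular and interprets no infinite group \cite{Hr93}. By Theorem \ref{T: main}, some sentence of $T$ has no finite or uncountable piecewise analytic model. As in the proof of Theorem \ref{T: algebraic}, this sentence has no model interpretable in an algebraically closed field.

For the last assertion, note that piecewise analytic sets are closed under projections. Indeed, given such a set $X$, choose $\FN$ containing it. By Lemma \ref{L: loci}(2) and (4), each point of the projection lies in a representative of its locus that is contained in the projection. There are only countably many such representatives. In a model of $T$ as in the statement, the atomic relations and their complements are piecewise analytic. Hence so are all existentially definable sets. Since $T$ is model complete \cite{Hol}, the model would be an uncountable piecewise analytic structure. This contradicts the first assertion.
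\end{proof}

\end{document}
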